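\documentclass[11pt]{article}
\usepackage{amsthm,amsfonts,amsmath}
\newtheorem{thm}{THEOREM}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title{\bf The Chandrasekhar Limit in a Model of White Dwarfs with Coulomb Forces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider a cold star made of relativistic electrons and static nuclei, with both Coulomb and Newtonian forces between all particles. The fine structure constant $\alpha$ is fixed, and may have its physical value, while the gravitational constant tends to zero. We prove that the ground state energy is then given by Chandrasekhar's variational principle, with the ideal Fermi gas replaced by the true equation of state of Coulomb matter, and we determine the limiting mass. Local neutrality is not assumed. The limiting mass is strictly smaller than Chandrasekhar's, and we compute the difference to first order in $\alpha$.
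\end{abstract}

\section{Introduction}

A white dwarf is supported against gravity by the Fermi pressure of its electrons. Chandrasekhar \cite{C} found that this is possible only below a certain mass, and much work has gone into deriving his theory from many-body quantum mechanics. L\'evy-Leblond \cite{Le} obtained the basic power laws, and Lieb and Thirring \cite{LT} located the critical particle number up to a constant factor. Lieb and Yau \cite{LY1} then proved that Chandrasekhar's theory becomes exact as the gravitational constant $G$ tends to zero.

The sharp results concern one species of particle with gravitational attraction only. In a white dwarf, however, gravity acts mainly on the nuclei and the pressure comes from the electrons. The two are tied together by a Coulomb force that is some $10^{36}$ times stronger than gravity. To apply \cite{LY1} one has to assume that the star is locally neutral and that the remaining electrostatic energy can be dropped. Both forces were kept in \cite{HNT}, but for nonrelativistic particles and in a limit in which Coulomb correlations play no role.

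For relativistic electrons these correlations never become negligible. At high density $\rho$ the kinetic energy per volume is of order $\rho^{4/3}$ and the Coulomb energy is of order $\alpha\rho^{4/3}$. The limiting mass must therefore depend on $\alpha$ and on the nuclear charge $Z$, however large the star is. Salpeter \cite{S} and Hamada and Salpeter \cite{HS} estimated this effect by perturbation theory. As far as we know, the many-body problem at fixed $\alpha$ has remained open, including the existence of a sharp asymptotic value for the limiting mass.

We solve this problem here. Theorem \ref{thm1} is preparatory and constructs the equation of state of the matter. Theorem \ref{thm2}, the main result, gives the energy of the star and its limiting mass. Theorem \ref{thm3} evaluates the Coulomb correction to that mass.

The obstacle is that the energy of Coulomb matter cannot be computed, and yet it has to be followed with a relative error that tends to zero. We take the way around this from Lieb and Loss \cite{LL}, who bounded binding energies in quantum electrodynamics without knowing the self-energy. Their idea is to read the inequality expressing the stability of relativistic matter as a bound on the Coulomb energy \emph{relative} to the kinetic energy. The Hamiltonian can then be compared with a function of a reference Hamiltonian whose ground state energy need not be known. Our reference Hamiltonian is that of massless Coulomb matter. The cost of cutting the star into cells, the gravitational effect of charge separation, and the gravitational attraction at short distances will each be bounded by a small multiple of it.

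Several other ingredients are borrowed. The use of neutral cells goes back to Lieb and Lebowitz \cite{LLe}, and sliding localization to Conlon, Lieb and Yau \cite{CLY}; see also \cite{GS,HLS}. Using many cell sizes at once is an idea from \cite{F,Gr}. Our averaged cell states are close to those of \cite{LLS2}, and the coarse graining of the attraction follows \cite{LP}. Exchange energies at high density were first justified in \cite{B,GSo}.

Two remarks delimit what is proved.\\
\noindent $\bullet$ No perturbative assumption is made in Theorems \ref{thm1} and \ref{thm2}. We only need the matter itself to be stable, with some margin. For $\alpha=1/137$ this covers all $Z\le 87$.\\
\noindent $\bullet$ The kinetic energy is that of \cite{LT,LY1}. Dirac spinors, photons, nuclear motion, nuclear reactions and general relativity are not included. We make no statement exactly at the critical coupling.

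Let $\hbar=c=1$. There are $N$ electrons of mass $m$, with $q$ spin states ($q=2$ in nature). There are $K$ nuclei of mass $M$ and integer charge $Z\ge1$, at distinct points $R_1,\dots,R_K$. Put
\[
V_{ee}=\sum_{i<j}\frac1{|x_i-x_j|},\qquad
V_{en}=\sum_{j,k}\frac1{|x_j-R_k|},\qquad
V_{nn}=\sum_{k<l}\frac1{|R_k-R_l|}.
\]
The Coulomb and Newton potentials are
\begin{equation}
V_c=V_{ee}-ZV_{en}+Z^2V_{nn},\qquad V_g=m^2V_{ee}+mMV_{en}+M^2V_{nn}.
\end{equation}
With $t_m(p)=\sqrt{p^2+m^2}-m$, the Hamiltonians of the matter and of the star are
\begin{equation}
H_m=\sum_{j=1}^Nt_m(p_j)+\alpha V_c,\qquad H=H_m-GV_g .
\end{equation}
In particular $H_0=T+\alpha V_c$, where $T=\sum_j|p_j|$. The total charge is $Q=ZK-N$.

A \emph{pure state} consists of the numbers $N$ and $K$, the points $R_k$, and a normalized antisymmetric wave function $\Psi\in H^{1/2}$. A \emph{state} is a statistical mixture of pure states in which $N,K,T$ and $V_c$ have finite expectation. It \emph{lives in} a cube if all its particles lie in that cube with certainty. The open cube of side $L$ centered at the origin is $\Lambda_L$. Inequalities between operators refer to expectation values. Finally,
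\[
D(\rho)=\frac12\iint\frac{\rho(x)\rho(y)}{|x-y|}\,dx\,dy .
\]

\section{Ground State Energy (bulk version)}

We start with matter in a box, without gravity, and allow any $m\ge0$.

The stability of relativistic matter is the inequality
\begin{equation}\label{stab}
V_c\ge-\kappa T ,
\end{equation}
valid for all $N$, $K$ and $R_k$, and also when the common nuclear charge is smaller than $Z$. By \cite{LLS1} and \cite[Theorem 2]{LY2}, respectively, one may take
\begin{equation}\label{kappa}
\kappa=\tfrac\pi2Z+2.2159\,q^{1/3}Z^{2/3}+1.0307\,q^{1/3}
\quad\text{or}\quad \kappa=\max\{\tfrac\pi2Z,\,47q\}.
\end{equation}
\emph{Throughout the paper we assume that $\alpha>0$ and $\kappa\alpha<1$.} Set $W=V_c+(\kappa+1)T$. As in \cite{LL}, we turn (\ref{stab}) into bounds in terms of the Hamiltonian itself. Since $H_0\ge(1-\kappa\alpha)T$ and $H_0\ge\alpha V_c$,
\begin{equation}\label{rel}
T\le W\le CH_0,\qquad H_0-mN\le H_m\le H_0 .
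\end{equation}
Constants $C,c>0$ may depend on the fixed parameters, but not on $\eps$ unless this is indicated.

The ideal gas constant is $\tau_0=\frac34(6\pi^2/q)^{1/3}$. We call a state \emph{locally neutral} if its mean charge density vanishes identically.

\begin{thm}[Equation of state]\label{thm1}
There is a convex function $e_m:[0,\infty)\to\R$ with the following properties.

{\rm(a)} If states live in $\Lambda_L$, with $L\to\infty$ along some sequence and $\av N/L^3\to\rho$, then $\liminf\av{H_m}/L^3\ge e_m(\rho)$.

{\rm(b)} For every $\rho$ and every sequence $L\to\infty$ there are locally neutral states as in {\rm(a)} with $\av{H_m}/L^3\to e_m(\rho)$.

{\rm(c)} There is $\tau=\tau(\alpha,Z,q)\ge(1-\kappa\alpha)\tau_0$ such that
\begin{equation}\label{sand}
\tau\rho^{4/3}-m\rho\le e_m(\rho)\le e_0(\rho)=\tau\rho^{4/3}.
\end{equation}

{\rm(d)} There is $b\in\R$, and for each $\eps>0$ there is $C_\eps$, such that for all $L>0$ every state living in $\Lambda_L$ with exactly $n$ electrons and $k$ nuclei satisfies
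\begin{equation}\label{cell}
\av{H_m}-bQ\ge L^3e_m(n/L^3)-\eps\Big(n+\frac{n^{4/3}}L\Big)-C_\eps\frac nL .
\end{equation}
\end{thm}

\begin{proof}
We need two inequalities, (\ref{field}) and (\ref{cut}). We state them now and derive them at the end of the proof.

Let $Q(z,s)$ be the total charge in the ball with center $z$ and radius $s$. The electrostatic energy on scales larger than $r$ is
\[
F_r=\frac1{2\pi}\int_r^\infty\frac{ds}{s^5}\int Q(z,s)^2\,dz .
\]
The first inequality is
\begin{equation}\label{field}
F_r\le CW+C(N+K)/r\qquad\text{for all }r>0 .
\end{equation}
For a state living in $\Lambda_L$, the balls with $|z|\le L$ and $2L\le s\le3L$ contain all the particles, so $F_L\ge cQ^2/L$. Since $ZK\le N+|Q|$, it follows that
\begin{equation}\label{charge}
Q^2\le C(LW+N+1).
\end{equation}

The second inequality concerns cutting a state into cells. Fix $0<\eps\le1/10$. Choose a smooth even function $0\le\chi\le1$, with compact support in $\Lambda_{1+\eps}$, equal to $1$ on $\Lambda_{1-\eps}$, and with $\sum_{z\in\mathbb Z^3}\chi(x-z)^2=1$. Given $\ell>0$, put $\chi_y(x)=\chi((x-y)/\ell)$, and call $y+\Lambda_{(1+\eps)\ell}$ the cell at $y$.

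We distribute the particles at random among the cells centered on a grid $u+\ell\mathbb Z^3$. Independently of everything else, the nucleus at $R_k$ goes to the cell at $y$ with probability $\chi_y(R_k)^2$. The electrons go to the cells at $y_1,\dots,y_N$ with probability $\|\Psi'\|^2$, where $\Psi'=\prod_j\chi_{y_j}(x_j)\Psi$, and their wave function becomes $\Psi'/\|\Psi'\|$. This function is antisymmetric within each cell. Tracing out the other cells therefore leaves a state living in each cell.

After averaging over the outcomes, the distribution of the positions is unchanged, and the cell at $y$ is in a state $\Gamma_y$ that does not otherwise depend on the grid. If $\gamma$ is the original one-electron density matrix, that of $\Gamma_y$ is $\chi_y\gamma\chi_y$. All one- and two-particle densities are multiplied by $\chi_y^2$ in each variable. Write
\[
[A]_\ell=\ell^{-3}\int\av A_{\Gamma_y}\,dy .
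\]
This is the expected sum of $A$ over the cells when $u$ is uniform modulo $\ell\mathbb Z^3$. We claim that there is $\Theta=\Theta(\eps)$ such that, for any $\ell_0>0$ and with $\log(\ell/\ell_0)$ uniform in $[0,\Theta]$,
\begin{equation}\label{cut}
\E[A]_\ell\le\av A+C\eps\av W+C_\eps\av{N+K}/\ell_0
\qquad\text{for }A=V_c,\ T,\ H_m .
\end{equation}
For $A=V_c$ and $A=T$ the constants do not depend on $\alpha$.

\medskip\noindent\emph{Definition of $e_m$ and proof of} (b) \emph{and} (c).
Call a locally neutral state living in a cube a \emph{block}. Its \emph{data} are $\av N$ and $\av{H_m}$, each divided by the volume of the cube. Let $\mathcal A\subset\R^2$ be the closure of the set of all data, and define
\[
e_m(\rho)=\inf\{w:(\rho,w)\in\mathcal A\}.
\]

Place independent blocks in disjoint cubes and antisymmetrize. The one-electron density matrices add, and hence so do the kinetic energies. The mean interaction of two blocks is that of their mean charge densities, which is zero. (The integrals converge absolutely, by the Hardy--Littlewood--Sobolev inequality and Daubechies' inequality $\int\rho^{4/3}\le C\av T$ for the electron density \cite{D}.) Thus the energies add.

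Filling a large cube with copies of two blocks shows that $\mathcal A$ is convex. Filling it with copies of one block, and using a diagonal argument, proves (b). The vacuum is a block and $H_m\ge-mN$, so $e_m(0)=0$.

Blocks with $\av N>0$ exist: take one electron in a smooth, compactly supported state $\phi$ and, with probability $1/Z$, one nucleus with distribution $|\phi|^2$. For $m=0$, dilations map the data $(\rho,w)$ to $(s^3\rho,s^4w)$, so $e_0(\rho)=\tau\rho^{4/3}$ with $\tau$ finite. Now (\ref{rel}) gives (\ref{sand}). In particular $e_m$ is continuous.

For a state living in $\Lambda_L$, the bound $0\le\gamma\le1$ shows that the spin matrix
\begin{equation}\label{occ}
n(p)=(2\pi/L)^3\,\widehat\gamma(p,p)\quad\text{satisfies}\quad0\le n(p)\le1 .
\end{equation}
Hence $\av T\ge\tau_0\av N^{4/3}/L$, and $\tau\ge(1-\kappa\alpha)\tau_0$.

\medskip\noindent\emph{Proof of} (a).
We may assume that $\av{H_m}/L^3\to w<\infty$. By (\ref{rel}) and (\ref{charge}), $\av W=O(L^3)$, $\av Q=O(L^2)$ and $\av K=O(L^3)$. Fix $\eps$, and then a large $\ell_0$. By (\ref{cut}) there is, for each $L$, an $\ell\in[\ell_0,e^\Theta\ell_0]$ with $[H_m]_\ell\le\av{H_m}+C\eps L^3$.

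Translate $\Gamma_y$ by $-y$ and average over $y\in\Lambda_{L+2\ell}$. This cube contains every $y$ whose cell meets $\Lambda_L$. The resulting state $\bar\Gamma$ lives in $\Lambda_{(1+\eps)\ell}$. Its electron density, its mean charge density and its energy are \emph{exactly}
\begin{equation}\label{bar}
\frac{\av N\,\chi(x/\ell)^2}{(L+2\ell)^3},\qquad
\frac{\av Q\,\chi(x/\ell)^2}{(L+2\ell)^3},\qquad
\frac{\ell^3\,[H_m]_\ell}{(L+2\ell)^3}.
\end{equation}
We make $\bar\Gamma$ locally neutral by mixing it, with weight $O(1/L)$, with a single electron in the state $\ell^{-3/2}\chi(x/\ell)$ or with a single nucleus distributed according to $\ell^{-3}\chi(x/\ell)^2$. Letting $L\to\infty$ gives
\[
(1+\eps)^3e_m\big((1+\eps)^{-3}\rho\big)\le w+C\eps .
\]
Now let $\eps\to0$.

\medskip\noindent\emph{Proof of} (d).
By convexity, $\mu=\inf_{\rho>0}e_m(\rho)/\rho$ equals $\lim_{\rho\to0}e_m(\rho)/\rho$, and $-m\le\mu\le0$. If a state lives in a cube and has $\av Q=0$, then $\bar\Gamma$ is already a block, so $[H_m]_\ell\ge\mu\av N$. Letting $\ell_0\to\infty$ and then $\eps\to0$ in (\ref{cut}) gives $\av{H_m-\mu N}\ge0$.

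Apply this to the mixture, with zero mean charge, of a state with $\av Q>0$ and a state with $\av Q<0$. It shows that $\av{H_m-\mu N}/\av Q$ is at least as large for the first state as for the second. Choose $b$ between these two nonempty sets of ratios. Then
\begin{equation}\label{plane}
\av{H_m}-b\av Q\ge\mu\av N
\end{equation}
for every state that lives in a cube.

Suppose that, for some $\eps$, (\ref{cell}) fails with $C_\eps=j$ for every $j\in\mathbb N$. We suppress the index $j$ and put $\rho=n/L^3$. By (\ref{plane}), $n\ge1$ and
\[
e_m(\rho)/\rho-\mu>\eps+j/L .
\]
Thus $\rho$ stays away from zero. The left side is then $O(\rho^{1/3})$, so $n^{1/3}=L\rho^{1/3}\to\infty$.

The failure of (\ref{cell}) also gives $\av{H_0}\le O(n^{4/3}/L)+|bQ|$. By (\ref{charge}), $Q^2=O(n^{4/3}+L|Q|)$, and $L=O(n^{1/3})$. Hence $Q=O(n^{2/3})$, and for large $j$
\[
\av{H_m}\le L^3e_m(\rho)-\eps n\rho^{1/3}.
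\]
If $\rho$ has a finite limit along a subsequence, then $L\to\infty$ and this contradicts (a). If $\rho\to\infty$, then $\av{H_0}\le(\tau-\eps/2)n\rho^{1/3}$ for large $j$. Dilating by $\rho^{1/3}$ gives states of unit density in cubes of side $n^{1/3}\to\infty$, and these contradict (a) for $m=0$.

\medskip\noindent\emph{Derivation of} (\ref{field}).
We use the formula of Fefferman and de la Llave \cite{FL},
\begin{equation}\label{fdl}
\frac1{|x-y|}=\frac1\pi\int_0^\infty\frac{ds}{s^5}\int dz\,1_{|x-z|<s}\,1_{|y-z|<s}.
\end{equation}
A ball containing $n$ electrons and $k$ nuclei contributes $v=\frac12[(Zk-n)^2-n-Z^2k]$ to $V_c$. The balls with $s>r$ together give $F_r-\frac2{3r}(N+Z^2K)$. For the others we use
\[
v\ge\tfrac12Z^2k\,1_{k\ge2}-\tfrac12(Z+1)^2n\,1_{k\ge1}.
\]
This is clear if $n=0$ or $k=0$. Otherwise, with $a=Zk-n$,
\[
v-\tfrac12Z^2k=\tfrac12a^2-Za-(Z+\tfrac12)n\ge-\tfrac12(Z+1)^2n .
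\]

Let $d(x)$ be the distance from $x$ to the nearest nucleus, and $d_k$ the distance from $R_k$ to the nearest other nucleus. A ball containing $x_j$ and a nucleus has $s\ge d(x_j)/2$. In the measure (\ref{fdl}), the balls with $s<r$ that contain both $R_k$ and its nearest neighbor have weight at least $1/d_k-4/(3r)$. Therefore
\begin{equation}\label{elec}
V_c\ge F_r+\frac{Z^2}2\sum_k\frac1{d_k}-C\sum_j\frac1{d(x_j)}-C\,\frac{N+K}r .
\end{equation}
For $K\le1$, Kato's inequality $|x|^{-1}\le\frac\pi2|p|$ now gives (\ref{field}).

For $K\ge2$, the balls $B_k=\{|x-R_k|<d_k/2\}$ are disjoint. Kato's inequality, the extension theorem for $H^{1/2}$ of a ball, and scaling give
\[
\int_{B_k}\frac{|f(x)|^2}{|x-R_k|}\,dx\le C\iint_{B_k\times B_k}\frac{|f(x)-f(y)|^2}{|x-y|^4}\,dx\,dy+\frac C{d_k}\int_{B_k}|f|^2 .
\]
The double integrals sum to at most $C(f,|p|f)$. Hence $1/d\le C|p|+U$, where $U=C/d_k$ on $B_k$ and $U=1/d$ outside these balls. Note that $\int U^4\le C\sum_k1/d_k$. By Young's and Daubechies' inequalities, for any $\theta>0$,
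\[
\sum_j\frac1{d(x_j)}\le C_\theta T+\theta\sum_k\frac1{d_k}.
\]
Inserting this in (\ref{elec}) with small $\theta$ proves (\ref{field}).

\medskip\noindent\emph{Derivation of} (\ref{cut}).
Since $\|\chi\|_2=1$ and $t_m$ has Lipschitz constant $1$,
\begin{equation}\label{conv}
\ell^{-3}\int\chi_y\,t_m(p)\,\chi_y\,dy=\int t_m(p+\xi/\ell)\,|\widehat\chi(\xi)|^2d\xi\le t_m(p)+C_\eps/\ell .
\end{equation}
This takes care of the kinetic energy.

In $[V_c]_\ell$ the kernel $1/|x|$ is replaced by $g(x/\ell)/|x|$, where $g=\chi^2*\chi^2$ and $1-3\eps\le g(0)\le1$. Write $g(x)=\int e^{ip\cdot x}\nu(p)\,dp$, with $\nu\ge0$ an even Schwartz function. The Fourier transform of $g(x/\ell)/|x|$ is $4\pi|\xi|^{-2}\Phi(\ell\xi)$, where
\[
\Phi(\xi)=\int\frac{|\xi|^2}{|\xi-p|^2}\,\nu(p)\,dp .
\]
Clearly $0\le\Phi(\xi)\le C_\eps|\xi|^2$. For $|\xi|\ge1$, expand the integrand to first order in $p$ on $|p|\le|\xi|/2$. The linear term integrates to zero, and $\nu$ decays rapidly in the remaining region. This gives $|\Phi(\xi)-g(0)|\le C_\eps|\xi|^{-2}$. Altogether $\Phi(\xi)-g(0)\le C_\eps\min\{|\xi|^2,|\xi|^{-2}\}$.

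Now average over $\ell$. The kernel $k(x)=\E[g(x/\ell)-g(0)]/|x|$ is continuous and vanishes at $x=0$. Its Fourier transform is integrable and is at most
\begin{equation}\label{four}
\frac{C_\eps}{\Theta|\xi|^2}\int_{\ell_0|\xi|}^\infty\min\{s^2,s^{-2}\}\frac{ds}s
\le\frac{C_\eps}{\Theta\,|\xi|^2(1+\ell_0^2|\xi|^2)} .
\end{equation}
Since $k(0)=0$, the pair sum with kernel $k$ equals the full quadratic form of the charge distribution, diagonal included. The form $F_r$ has a Fourier kernel proportional to
\[
|\xi|^{-2}\int_{r|\xi|}^\infty(\sin s-s\cos s)^2\frac{ds}{s^5}\ \ge\ \frac c{|\xi|^2(1+r^2|\xi|^2)} .
\]
Comparing this with (\ref{four}), we obtain
\[
\E[V_c]_\ell\le g(0)\av{V_c}+C_\eps\Theta^{-1}\av{F_{\ell_0}} .
\]
By (\ref{stab}), $g(0)V_c\le V_c+3\eps\kappa T$. Choosing $\Theta\ge C_\eps/\eps$ and using (\ref{field}) proves (\ref{cut}).
\end{proof}

The number $-\mu$ is the binding energy per electron of neutral matter at zero pressure. By (\ref{stab}) and minimization of $t_m(p)-\kappa\alpha|p|$, it is at most $m(1-\sqrt{1-\kappa^2\alpha^2})$. The term $bQ$ in (\ref{cell}) accounts for the fact that an isolated ion can have a lower energy per electron than neutral matter. It cancels when the cells of a neutral star are added up.

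\section{Ground State Energy (stellar version)}

We now switch on gravity. Let $m,M>0$ and $N=ZK$. Let $E(N)$ be the infimum of $\av H$ over all wave functions and all nuclear positions. There is no container.

The mass per electron is $\bar m=m+M/Z$. With $\rho$ ranging over nonnegative functions in $L^{4/3}(\R^3)$ with $\int\rho=1$, define
\begin{equation}
\mathcal E(\lambda)=\inf_\rho\Big\{\int e_m(\rho(x))\,dx-\lambda D(\rho)\Big\},
\qquad \sigma=\sup_\rho\frac{D(\rho)}{\int\rho^{4/3}} .
\end{equation}
Numerically $\sigma\approx1.092$ \cite{LO}. By (\ref{sand}), the concave function $\mathcal E$ is finite, and hence continuous, for $0<\lambda<\tau/\sigma$.

\begin{thm}[Energy and limiting mass of the star]\label{thm2}
Keep $\alpha,Z,q,m,M$ fixed. Let $N\to\infty$ and $G\to0$ with $G\bar m^2N^{2/3}\to\lambda>0$. Then
\begin{equation}
\begin{cases}
E(N)/N\to\mathcal E(\lambda)&\text{if }\lambda<\tau/\sigma\quad(\text{Case A}),\\[2pt]
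E(N)=-\infty\ \text{for all large }N&\text{if }\lambda>\tau/\sigma\quad(\text{Case B}).
\end{cases}
\end{equation}
\end{thm}

\begin{proof}
We begin with the lower bound in Case A. Fix a small $\eps$. The symbol $o(1)$ refers to $N\to\infty$ at fixed $\eps$, and is uniform in the state.

\medskip\noindent\emph{Transfer of the weight to the electrons.}
With $\beta=M/Z$ and $B=ZV_{en}-2V_{ee}$ we have the identity
\[
V_g=\bar m^2V_{ee}+\bar m\beta B+\beta^2V_c .
\]
The expression $\eps^2V_{ee}-\eps B+V_c$ is $(1+\eps)^2$ times the Coulomb potential for nuclear charge $Z/(1+\eps)$. By (\ref{stab}) it is at least $-4\kappa T$. Hence $B\le\eps V_{ee}+\eps^{-1}(V_c+4\kappa T)$. Since $G\to0$, (\ref{rel}) gives
\begin{equation}\label{transfer}
GV_g\le(1+\eps)G\bar m^2V_{ee}+o(1)H_0 .
\end{equation}
This inequality takes the place of the assumption of local neutrality.

\medskip\noindent\emph{Localization of the size.}
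The star might have collapsed with some small probability, so the cell size has to be adapted to the configuration.

Let $\delta_i$ be the distance from $x_i$ to the nearest other electron. Lieb and Yau \cite[Theorem 5]{LY2} proved that $\sum_i\delta_i^{-1}\le CT$. Moreover, for any set $I$ of electrons,
\begin{equation}\label{newton}
\sum_{i<j,\ i,j\in I}\frac1{|x_i-x_j|}\le C|I|^{2/3}\sum_{i\in I}\frac1{\delta_i}.
\end{equation}
To see this, spread each electron uniformly over the ball of radius $\delta_i/2$ around it. These balls are disjoint. Newton's theorem and $D(\rho)\le\sigma(\int\rho)^{2/3}\int\rho^{4/3}$ then give (\ref{newton}).

Let $r(X)$ be the least radius of a closed ball containing at least $\eps^{3/2}N$ of the points $X=(x_1,\dots,x_N)$. For large $N$ we have $V_{ee}\ge c\eps^3N^2/r$. By (\ref{newton}),
\begin{equation}\label{size}
N/r\le C_\eps N^{-1/3}T=o(1)T .
\end{equation}

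Choose a smooth $\varphi$ supported in $[1,3]$ with $\sum_{\nu\in\mathbb Z}\varphi(t-\nu)^2=1$. Put $f_\nu=\varphi(\log_2r-\nu)$, a symmetric function of the electrons. If $X$ and $X'$ differ only in the $j$-th point, then $|r(X)-r(X')|\le|x_j-x_j'|$, and so
\[
\Delta(X,X'):=\sum_\nu\big(f_\nu(X)-f_\nu(X')\big)^2\le C\min\{1,\,|x_j-x_j'|^2/r(X)^2\}.
\]
By \cite[Theorem 7.12]{An}, $(f,t_m(p)f)=\iint k_m(x-y)|f(x)-f(y)|^2dx\,dy$ with $0\le k_m(x)\le C|x|^{-4}$. Consequently
\begin{align*}
&\sum_\nu\big(f_\nu\Psi,t_m(p_j)f_\nu\Psi\big)-\big(\Psi,t_m(p_j)\Psi\big)\\
&\qquad=\operatorname{Re}\iint k_m(x_j-x_j')\,\Delta(X,X')\,\overline{\Psi(X)}\,\Psi(X')\,dX\,dx_j'
\le C\av{1/r}.
\end{align*}
In the last step we used Schwarz's inequality and the symmetry of $\Delta$. Thus
\[
(\Psi,H\Psi)\ge\sum_\nu\big(f_\nu\Psi,(H-CN/r)f_\nu\Psi\big).
\]
It suffices to bound $\av{H-CN/r}$ from below for a normalized wave function on whose support $2s\le r\le8s$, for some $s>0$. For such a wave function $N/s\le o(1)\av T$, by (\ref{size}).

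\medskip\noindent\emph{Near and far pairs.}
Split $V_{ee}=V_{\rm near}+V_{\rm far}$ according to whether $|x_i-x_j|<s$ or not. Tile space by cubes of side $s$, and consider the concentric cubes of side $3s$. Each near pair lies in one of the latter, and each electron lies in at most $27$ of them. Each of them holds at most $C\eps^{3/2}N$ electrons, because $r>s$. Applying (\ref{newton}) in each gives
\begin{equation}\label{near}
G\bar m^2\av{V_{\rm near}}\le C\eps\av T .
\end{equation}

Next cut the state into cells as in (\ref{cut}), with $e^\Theta\ell_0=\eps s$. Then $N/\ell_0\le o(1)\av T$, and the cells have side $L=(1+\eps)\ell$ and diameter at most $2\eps s$. For each outcome, let $n_y$ be the number of electrons in the cell at $y$. Define $\rho=n_y/L^3$ on the cube of side $L$ centered at $(1+\eps)y$. These cubes tile space, and $\int\rho=N$.

Suppose that two electrons with $|x_i-x_j|\ge s$ are assigned to $y$ and $y'$. Any two points of the corresponding cubes are at distance at most
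\[
(1+\eps)(|x_i-x_j|+4\eps s)\le(1+6\eps)|x_i-x_j| .
\]
Hence, with $\E$ now denoting the average over $\ell$, the grid and the outcome,
\begin{equation}\label{far}
\av{V_{\rm far}}\le(1+6\eps)\,\E D(\rho).
\end{equation}

Put $Y=\av{H_m}+mN$ and $I(\rho)=\int e_m(\rho)+mN$. By (\ref{rel}) and (\ref{sand}), $Y\ge\av{H_0}\ge c\av W$ and $I(\rho)\ge\tau\int\rho^{4/3}$. Apply (\ref{cell}) to every cell and add. The terms $bQ$ cancel because the star is neutral. Together with (\ref{cut}) this gives, for large $N$,
\[
(1+C\eps)Y\ge(1-C\eps)\,\E I(\rho)-\eps N .
\]
Combining this with (\ref{transfer}), (\ref{size}), (\ref{near}) and (\ref{far}), we find
\[
\av{H-CN/r}+mN\ge\E\Big[(1-C\eps)I(\rho)-(1+C\eps)\lambda N^{-2/3}D(\rho)\Big]-\eps N .
\]
Write $\rho(x)=\tilde\rho(N^{-1/3}x)$, so that $\int\tilde\rho=1$ and $D(\rho)=N^{5/3}D(\tilde\rho)$. The right side is then at least
\[
N\big[(1-C\eps)(\mathcal E(\lambda')+m)-\eps\big],\qquad \lambda'=\lambda\,\frac{1+C\eps}{1-C\eps}.
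\]
For small $\eps$ we have $\lambda'<\tau/\sigma$. Letting $\eps\to0$ proves $\liminf E(N)/N\ge\mathcal E(\lambda)$.

\medskip\noindent\emph{The upper bound.}
Let $\rho$ be a step function with $\int\rho<1$, taking the values $\rho_A$ on finitely many disjoint cubes $A$. After subdividing the cubes we may assume that
\[
D_*=\frac12\sum_{A\ne A'}\frac{\rho_A|A|\,\rho_{A'}|A'|}{\sup\{|x-x'|:x\in A,\ x'\in A'\}}
\]
is as close to $D(\rho)$ as we wish. In what follows, constants may depend on $\rho$ and on the cubes.

For each $A$ choose a block whose data are within $\eps$ of $(\rho_A,e_m(\rho_A))$, and fill $N^{1/3}A$ with independent copies of it. Let $N'$ be the resulting random number of electrons. Since the energies of blocks add,
\[
\av{H_m+mN'}\le N\Big(\int\big(e_m(\rho)+m\rho\big)+C\eps\Big).
\]
Call a pure component \emph{typical} if, in every $N^{1/3}A$, both the number of electrons and $Z$ times the number of nuclei are within $2\eps N|A|$ of $N\rho_A|A|$. By the law of large numbers, the typical components have probability tending to $1$. Since $H_m+mN'\ge0$, one of them satisfies\[
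\av{H_m}\le N\Big(\int e_m(\rho)+C\eps\Big),\qquad V_g\ge\bar m^2N^{5/3}(D_*-C\eps).
\]
For small $\eps$ it has fewer than $N$ electrons and fewer than $K$ nuclei. Add the missing particles far from it and from each other, with the electrons in widely spread wave functions. This changes the energy by an arbitrarily small amount. Therefore
\[
\limsup E(N)/N\le\int e_m(\rho)-\lambda D(\rho).
\]
Convexity and (\ref{sand}) show that the slopes of $e_m$ are $O(1+\rho^{1/3})$. The right side is thus continuous on $L^1\cap L^{4/3}$, and the bound extends to every $\rho$ with $\int\rho=1$. This proves Case A.

In Case B there is a $\rho$ with $\tau\int\rho^{4/3}<\lambda D(\rho)$. The same construction, with $H_0$ in place of $H_m$, gives for large $N$ a pure state with $\av{H_0-GV_g}<0$. Shrinking this state multiplies that expectation by an arbitrarily large factor. Since $H\le H_0-GV_g$, we conclude that $E(N)=-\infty$.
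\end{proof}

Adding distant particles also shows that $E(N+Z)\le E(N)$. The stable stars are therefore those with $N$ up to some $N_c(G)$. By Theorem \ref{thm2}, the limiting mass $M_c=\bar mN_c$ satisfies
\begin{equation}\label{mass}
\lim_{G\to0}\frac{M_c}{M_{\rm Ch}}=\Big(\frac{\tau(\alpha,Z,q)}{\tau_0}\Big)^{3/2},
\qquad M_{\rm Ch}=\frac{(\tau_0/\sigma)^{3/2}}{G^{3/2}\,\bar m^2}.
\end{equation}
For $q=2$ we have $(\tau_0/\sigma)^{3/2}\approx3.10$, and $M_{\rm Ch}$ is Chandrasekhar's mass. Thus the entire effect of the Coulomb forces on the limiting mass is to replace the constant $\tau_0$ by $\tau$.

Case A is not restricted to dense stars. The function $e_m$ also describes matter at ordinary densities, so the same variational principle governs the energy of planet-sized bodies made of one element.

\section{Ground State Energy (weak coupling version)}

It remains to evaluate $\tau$, for which we may set $m=0$. Two constants appear. The first is Dirac's exchange constant $c_x=\frac34(6/\pi q)^{1/3}$. The second comes from classical point nuclei in a background $\beta\ge0$, whose energy is
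\[
J(\beta,R)=Z^2V_{nn}-Z\sum_k\int\frac{\beta(x)}{|x-R_k|}\,dx+D(\beta).
\]
By scaling there is a number $c_J$, independent of $Z$ and of the density $\rho>0$, such that
\begin{equation}\label{jel}
\liminf_{L\to\infty}\ L^{-3}\inf_{K,\ R_k\in\Lambda_L}J(\rho1_{\Lambda_L},R)=-c_JZ^{2/3}\rho^{4/3}.
\end{equation}
This is the jellium constant. It is known that $1.4442\le c_J\le1.4508$, the lower bound coming from the body-centered cubic lattice \cite{LN,LLS3}.

\begin{thm}[Coulomb correction]\label{thm3}
Whenever $\kappa\alpha<1$,
\begin{equation}\label{two}
(1-\kappa\alpha)\tau_0\le\tau\le\tau_0-\alpha\big(c_x+c_JZ^{2/3}\big).
\end{equation}
The upper bound is exact to first order: for fixed $Z$ and $q$,
\begin{equation}\label{first}
\tau=\tau_0-\alpha\big(c_x+c_JZ^{2/3}\big)+o(\alpha)\qquad\text{as }\alpha\to0 .
\end{equation}
\end{thm}

\begin{proof}
The lower bound in (\ref{two}) is part of Theorem \ref{thm1}. Let $P$ be the projection onto $|p|<1$ and let $\rho=q/6\pi^2$ be its density. Its kinetic energy per volume is $\tau_0\rho^{4/3}$, and its exchange energy per volume is
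\[
\frac12\int\frac{\tr_{\mathbb C^q}|P(x,0)|^2}{|x|}\,dx=c_x\rho^{4/3}.
\]

\medskip\noindent\emph{The upper bound.}
Choose cubes $\Lambda_L$ and nuclei that realize (\ref{jel}). They have $K=O(L^3)$, because $J\ge cK(K-1)/L-CKL^2$.

Let $\eta$ be a radial probability density supported in $|x|<a$, with $\sqrt\eta$ smooth, and put $\theta=(1_{\Lambda_L}*\eta)^{1/2}$. Then $\|\theta\|_2^2=L^3$ and $\|\nabla\theta\|_2^2=O(L^2)$. For the electrons take the quasi-free state with density matrix $\theta P\theta$. It is a mixture of Slater determinants, with density $\rho\theta^2$, and
\[
\av T\le\tau_0\rho^{4/3}L^3+\rho\,(\theta,|p|\theta)=\tau_0\rho^{4/3}L^3+o(L^3).
\]
By Wick's rule, $\av{V_c}=J(\rho\theta^2,R)-c_x\rho^{4/3}L^3+o(L^3)$. Convexity of $D$ gives $D(\rho\theta^2)\le D(\rho1_{\Lambda_L})$. By Newton's theorem, smoothing lowers the potential of the background by at most $Ca^2$. Hence
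\[
J(\rho\theta^2,R)\le J(\rho1_{\Lambda_L},R)+Ca^2K .
\]
Apply Theorem \ref{thm1}(a) and let $a\to0$.

\medskip\noindent\emph{The lower bound in} (\ref{first}).
Let $\alpha_j\to0$. By Theorem \ref{thm1}(b) there are locally neutral states living in cubes of side $L=L_j\to\infty$ with
\[
\big|\av N/L^3-\rho\big|\le\alpha_j^2,\qquad
\av{T+\alpha_jV_c}/L^3\le\tau(\alpha_j)\rho^{4/3}+\alpha_j^2 .
\]
Since $\av T/L^3\ge\tau_0\rho^{4/3}-C\alpha_j^2$, we have
\[
\alpha_j\av{V_c}/L^3\le(\tau(\alpha_j)-\tau_0)\rho^{4/3}+C\alpha_j^2 .
\]
It therefore suffices to show that
\begin{equation}\label{goal}
\liminf_j\av{V_c}/L^3\ge-\big(c_x+c_JZ^{2/3}\big)\rho^{4/3}.
\end{equation}

We use the relative bound (\ref{stab}) once more. It gives $(1-\kappa\alpha_j)\av T\le\av{T+\alpha_jV_c}$. As $\tau\le\tau_0$, we obtain $\av T/L^3\to\tau_0\rho^{4/3}$ and $\av W=O(L^3)$. For the matrices $n_j(p)$ of (\ref{occ}) this means
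\[
\int\big||p|-1\big|\,\tr|n_j(p)-P(p)|\,dp=\int(|p|-1)\tr\big(n_j(p)-P(p)\big)\,dp\to0 .
\]
Thus $n_j\to P$ in $L^1((1+|p|)dp)$.

Fix $\eps$ and $\ell$, and write $\chi_0(x)=\chi(x/\ell)$. Pick at random a pure component of the $j$-th state and a uniformly distributed $y\in\Lambda_{L+2\ell}$, and translate by $-y$. Let $\Psi_j$ be the resulting random wave function and $\gamma_j$ its one-electron density matrix. Until the last paragraph of the proof, $\E$ refers to this choice.

For compactly supported $f$, the integration over $y$ may be extended to $\R^3$ with an error $O(1/L)$. This gives
\[
\E(f,\gamma_jf)=\int\big(\widehat f(p),n_j(p)\widehat f(p)\big)\,dp+o(1)\to(f,Pf).
\]
Since $0\le\gamma_j\le1$, the convergence holds for all $f\in L^2$. In terms of annihilation and creation operators,
\begin{equation}\label{sea}
\E\|a(f)\Psi_j\|^2\to0\quad\text{if }Pf=0,\qquad
\E\|a^*(f)\Psi_j\|^2\to0\quad\text{if }Pf=f .
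\end{equation}
By the anticommutation relations, the expectation in $\Psi_j$ of any fixed product of such operators converges in mean to its value in the Fermi sea.

We draw two conclusions for the cell at the origin. First, let
\[
S_j=(1+|p|)^{1/2}\chi_0\gamma_j\chi_0(1+|p|)^{1/2},
\]
and let $S$ be the same operator with $P$ in place of $\gamma_j$. The matrix elements of $S_j$ between smooth functions converge in mean to those of $S$. By the identity in (\ref{conv}), $\E\tr S_j\to\tr S$. For any projection $\Pi$,
\[
\|S_j-\Pi S_j\Pi\|_1\le2\big(\tr S_j\,\tr(1-\Pi)S_j\big)^{1/2}.
\]
Taking $\Pi$ of finite but large rank shows that $\E\|S_j-S\|_1\to0$. By Kato's inequality, the potential generated by the electrons in the cell differs from that of $\rho\chi_0^2$ by at most $\frac\pi2\|S_j-S\|_1$, uniformly in space.

Second, by (\ref{fdl}) the electron repulsion in the cell is
\[
\frac1{2\pi}\int\frac{ds}{s^5}\int dz\sum_{i,i'}\|a(u_i)a(u_{i'})\Psi_j\|^2,
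\qquad u_i=\chi_0\,1_{|x-z|<s}\,\phi_i ,
\]
where $(\phi_i)$ is an orthonormal basis. Each term lies in $[0,1]$ and converges in mean. Truncate the sums and the integrals, and remove the truncation after $j\to\infty$. This shows that the repulsion is at least its Fermi sea value, up to an error tending to zero in probability. Since $\chi^2*\chi^2\le1$, that value is at least $D(\rho\chi_0^2)-c_x\rho^{4/3}\ell^3$.

Let $v_j$ be the expectation of $V_c$ in the cell, given the pure component and $y$. For $k$ nuclei in the cell, $J(\rho\chi_0^2,R)\ge c_\ell k(k-1)-C_\ell k$. Hence a uniformly small change of the potential changes $\inf_RJ$ only slightly, the infimum being over any number of nuclei in the cell. It follows that
\[
v_j\ge\inf_RJ(\rho\chi_0^2,R)-c_x\rho^{4/3}\ell^3-\text{(a term tending to zero in probability)}.
\]
By (\ref{stab}) we also have $v_j\ge-\kappa\tr S_j$, and the right side is uniformly integrable. Since $\E v_j=\ell^3(L+2\ell)^{-3}[V_c]_\ell$, we conclude that
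\begin{equation}\label{almost}
\liminf_j\,[V_c]_\ell/L^3\ge\ell^{-3}\inf_RJ(\rho\chi_0^2,R)-c_x\rho^{4/3}.
\end{equation}

To compare this with (\ref{jel}), let $\Lambda=\Lambda_{(1+\eps)\ell}$. Add the background $\rho(1_\Lambda-\chi_0^2)$, together with a Poisson process of nuclei that neutralizes it on average. This does not change the mean value of $J$. Therefore
\[
\inf_RJ(\rho\chi_0^2,R)\ge\inf_RJ(\rho1_\Lambda,R)\ge-(1+\eps)^3c_JZ^{2/3}\rho^{4/3}\ell^3-o(\ell^3)
\]
as $\ell\to\infty$.

Finally, average (\ref{almost}) over $\ell$ as in (\ref{cut}). Fatou's lemma applies because $[V_c]_\ell\ge-\kappa[T]_\ell\ge-C_{\eps,\ell_0}L^3$. Insert the result in (\ref{cut}), let $\ell_0\to\infty$, and then let $\eps\to0$. This proves (\ref{goal}).
\end{proof}

By (\ref{mass}) and (\ref{two}), Coulomb forces strictly lower the limiting mass. To obtain numbers, take $\alpha=1/137$, $q=2$, and the first value of $\kappa$ in (\ref{kappa}). Then
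\begin{align*}
0.90&\le\lim M_c/M_{\rm Ch}\le0.986&&\text{for helium }(Z=2),\\
0.78&\le\lim M_c/M_{\rm Ch}\le0.975&&\text{for carbon }(Z=6).
\end{align*}
The lower bounds reflect the size of the known value of $\kappa$. Formula (\ref{first}) suggests that the truth is close to the upper bounds, although we have not estimated the remainder numerically.

The term $c_JZ^{2/3}$ is the lattice correction used by Salpeter \cite{S}. It has been derived here without assuming that the nuclei form a crystal. His exchange term differs from $c_x$ because he works with Dirac electrons. Proving Theorem \ref{thm2} for such a model remains open.

\end{document}
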